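\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bE}{\bar E}
\newcommand{\bc}{\bar c}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfr}{\mathsf{r}}

\begin{document}
\title{Optimal Energy Growth in the Fermi--Pasta--Ulam Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the infinite quartic Fermi--Pasta--Ulam lattice can concentrate energy from bounded initial data. The energy of a site is at most $O(t^{4/3})$, and we prove that a generic datum in any large ball of $\ell^\infty$ attains this rate along a sequence of times. The propagation cone $|n|\lesssim t^{4/3}$ is therefore also sharp. The proof accelerates a solitary wave, which absorbs almost all the energy of the oscillations that it overtakes. A B\"acklund-type transformation gives the stability of the wave, and the Borsuk--Ulam theorem supplies the oscillations.
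\end{abstract}

\section{Introduction}

The solitons of the Toda lattice are very rigid. Mizumachi and Pego \cite{MP} and Benes, Hoffman and Wayne \cite{BHW} proved that they are asymptotically stable, even through collisions. Moreover, conservation of the Lax spectrum bounds the velocities and forces of every solution with bounded data, for all time \cite[Ch.~12]{T}. Thus a Toda soliton cannot grow indefinitely at the expense of its surroundings, however much energy these contain. A principal reason for studying the Toda lattice is to learn how much of this picture survives in the non-integrable Fermi--Pasta--Ulam (FPU) lattice
\begin{equation}\label{fpu}
\dot r_n=p_n-p_{n+1},\qquad \dot p_n=V'(r_{n-1})-V'(r_n),\qquad V(r)=\tfrac12r^2+\tfrac14r^4 .
\end{equation}
Here $p_n$ is the velocity of the $n$th particle and $r_n$ is the compression of the $n$th spring, $n\in\Z$.

We show that for bounded data \eqref{fpu} lies at the opposite extreme from the Toda lattice. Up to a constant, it concentrates energy as quickly as the local conservation of energy permits.

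\subsection{Hamiltonian Formulation}

Put $u=(r,p)$, $(Sx)_n=x_{n+1}$ and $J(f,g)=((I-S)g,(S^{-1}-I)f)$. Then \eqref{fpu} reads $\dot u=JH'(u)$, with $H=\sum e_n$ and $e_n=\frac12p_n^2+V(r_n)$. Let $B_M=\{u:\sup_n\max(|r_n|,|p_n|)\le M\}$. We give $B_M$ the product topology, in which it is a compact metrizable space.

We recall two standard estimates. Suppose that $u(0)\in B_M$ and $1+\|r\|_\infty\le A$ on $[-t,t]$. We have $\dot e_n=j_{n-1}-j_n$, where $j_n=p_{n+1}V'(r_n)$ satisfies $|j_n|\le CA(e_n+e_{n+1})$. Gronwall's inequality for $\sum_n e^{-|n-k|/(1+At)}e_n$ gives $e_k\le C_M(1+At)$. The least admissible $A$ therefore satisfies $A^4\le C_M(1+At)$. So the flow is global in $\ell^\infty$, and
\begin{equation}\label{upper}
\sup_n e_n(t)\le C_M(1+|t|)^{4/3}.
\end{equation}
Next, let $\tilde u$ be a second such solution whose data agree with those of $u$ for $|n-k|\le d$. Gronwall's inequality for $\sup_ne^{-|n-k|}(A|r_n-\tilde r_n|+|p_n-\tilde p_n|)$ gives
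\begin{equation}\label{cone}
|u_k(s)-\tilde u_k(s)|\le CMA\,e^{CAt-d},\qquad |s|\le t .
\end{equation}

\subsection{Main Results}

\begin{theorem}\label{main}
There is an $M_0$ such that for each $M\ge M_0$ there is a number $\theta_M\in(0,\infty)$ with the following property. Every solution of \eqref{fpu} with data in $B_M$ satisfies
\[
\limsup_{t\to\infty}\ t^{-4/3}\sup_n e_n(t)\le\theta_M,
\]
and equality holds for a dense $G_\delta$ set of data in $B_M$.
\end{theorem}

We say that a datum has \emph{maximal growth} if this upper limit is positive. By \eqref{upper} and \eqref{cone}, data at a distance greater than $C_Mt^{4/3}$ have exponentially small influence at time $t$. This cannot be improved.

\begin{corollary}\label{light}
For $M\ge M_0$ there is a $\lambda>0$ such that, for arbitrarily large $t$, there are two data in $B_M$ which agree for $|n|\le\lambda t^{4/3}$ and for which the values of $e_0(t)$ differ by at least $\lambda t^{4/3}$.
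\end{corollary}

The mechanism involves the solitary waves $U_c$ of large speed $c$, which are constructed in Lemma \ref{family}.

\begin{theorem}\label{accel}
For each $\epsilon>0$ at least one of the following holds.
\begin{enumerate}
\item[(a)] Some datum in $B_\epsilon$ has maximal growth.
\item[(b)] For every sufficiently large $c_0$ there are a solution with $u(0)\in U_{c_0}(0)+B_{2\epsilon}$ and functions $c(t)\asymp t^{1/3}$, $X(t)\asymp t^{4/3}$ (as $t\to\infty$) such that
$|u_n(t)-U_{c(t)}(X(t))_n|\le Ce^{|n-X(t)|}$ for all $n$ and all $t\ge0$.
\end{enumerate}
In either case every sufficiently fast wave $U_c$ lies within $2\epsilon$, in $\ell^\infty$, of a datum with maximal growth.
\end{theorem}

\begin{remark}
The $\alpha+\beta$ model $V=\frac12r^2+\frac\alpha3r^3+\frac\beta4r^4$ with $\alpha^2<3\beta$ reduces to \eqref{fpu} by a shift of $r$ and a rescaling. So Theorem \ref{main} and Corollary \ref{light} hold for it too.
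\end{remark}

\begin{remark}
We do not decide whether (a) holds for small $\epsilon$. For this reason $M_0$ is not effective, and the rate in Theorem \ref{main} is obtained only along a sequence of times. Nothing is claimed about data that are typical for a Gibbs measure.
\end{remark}

The dynamics of infinite anharmonic lattices was constructed by Lanford, Lebowitz and Lieb \cite{LLL} and by Marchioro, Pellegrinotti and Pulvirenti \cite{MPP}. Bounds on the local energy and on the speed of propagation were obtained in \cite{MPPT,BCDM,BM}. For quartic chains, Butt\`a and Marchioro \cite{BM} bound the growth of the local energy by $t^{4/3+o(1)}$, for data whose energy density may diverge logarithmically. They also obtain an almost linear cone for almost every state in equilibrium. These are upper bounds. We know of no earlier lower bound for \eqref{fpu} that grows like a power of $t$.

Solitary waves of FPU lattices exist by the work of Friesecke and Wattis \cite{FW}. They are stable at small amplitude \cite{FP,M}, and at high energy for singular potentials \cite{HM}. These theorems concern perturbations of small total energy, and they do not cover the fast waves of \eqref{fpu}. We borrow the weighted spaces and the modulation method from \cite{FP}. From \cite{MP,BHW} we take the idea of conjugating the linearized flow to one without neutral modes. As \eqref{fpu} has no known B\"acklund transformation, we use a discrete Moutard transformation of the linearized equation; compare Martel's treatment of the generalized KdV equation \cite{Ma}.

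That large solitons of a non-integrable system should feed on weaker waves is the ``soliton turbulence'' scenario of Zakharov et al.\ \cite{Z}. Locking to a slowly varying phase is familiar from the theory of autoresonance. The main difficulty here is that the weaker waves must be prepared at time zero and then evolve nonlinearly for a very long time. The topological argument of Section \ref{secBU} finds suitable bounded data without describing that evolution.

\section{Linear stability and scattering for the limiting wave}

After rescaling, fast waves of \eqref{fpu} approach a wave of speed one for the potential $r^4/4$. In this section we show (i) that this wave is linearly stable, (ii) that it sets a static strain in motion, and (iii) that, by time reversal, it can absorb a wave packet completely. Let $\chi$ be the indicator function of $[-\frac12,\frac12]$.

\begin{lemma}[The limiting profile]\label{profile}
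There are even, positive, integrable, log-concave functions $R,P$ with $R=\chi*P$ and $P=\chi*R^3$ such that, for all $x$,
\[
\alpha(x):=\frac{R(x-\frac12)^3R(x+\frac12)^3}{P(x)^2}\le0.374,\qquad
\beta(x):=\frac{3P(x-\frac12)P(x+\frac12)}{R(x)^4}\le2.06 .
\]
\end{lemma}

The proof is given in the Appendix. We have $P(x+\frac12)\le R(x)^3\le P(x-\frac12)$ and $R(x+1)\le R(x)^3$ for $x\ge1$. So $R$, $P$ and their derivatives decay faster than any exponential.

Set $U(s)_n=(R(n-s),P(n-s-\frac12))$, $a=3R^2$ and $a_n(s)=a(n-s)$. A prime on a lattice quantity denotes $d/ds$. For $z=(z^r,z^p)$ the linearized equation is
\begin{equation}\label{lin}
z'=\A z,\qquad \A=J\mathcal H,\qquad (\mathcal Hz)_n=(a_nz^r_n,z^p_n).
\end{equation}
Let $\Phi(s,s_0)$ be its evolution operator. Far from the wave, $\A$ reduces to $\A_0z=((I-S)z^p,0)$. We use the norms and functionals
\[
\|z\|_{\gamma,s}=\|e^{\gamma(n-s)}z_n\|_{\ell^2},\qquad |z|_s=\sup_ne^{-|n-s|}|z_n|,
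\]
\[
\ell_1(z)=\sum_n\big[R(n-s)^3z_n^r+P(n-s-\tfrac12)z_n^p\big],\qquad \ell_2(z)=\langle\mathcal HU',z\rangle .
\]
The space with norm $\|\cdot\|_{\gamma,0}$ is $\ell^2_\gamma$. Note that $U'$ solves \eqref{lin}, that $\ell_1$ is conserved by \eqref{lin}, and that $\ell_1(U')=0<\ell_2(U')$.

\subsection{A B\"acklund-type transformation removes the neutral modes}

\begin{proposition}\label{stab}
For every $\gamma>0$ the map $\mathcal M=S\Phi(1,0)$ has spectral radius less than one on $\{z\in\ell^2_\gamma:\ell_1(z)=0\}/\mathrm{span}\,U'(0)$.
\end{proposition}

\begin{proof}
The map $\mathcal M_0=Se^{\A_0}$ has spectral radius $e^{-\gamma}$. By Duhamel's formula, $\mathcal M-\mathcal M_0$ is compact and takes values in every weighted space. Hence the spectral subspace $N$ of $\mathcal M|_{\ker\ell_1}$ for eigenvalues of modulus at least one is finite dimensional. By the Neumann series for the resolvent of $\mathcal M_0$, it does not depend on $\gamma$. We take $\gamma=2\gamma_0$, where $\sinh\gamma_0=1$, and show that $N=\mathrm{span}\,U'(0)$.

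Given a solution $z$ with $\ell_1(z)=0$, define
\begin{align*}
b_{2n}&=P(n-s-\tfrac12),& m_{2n}&=1,& y_{2n}&=\textstyle\sum_{k\ge n}z^r_k,\\
b_{2n+1}&=R(n-s)^3,& m_{2n+1}&=1/a_n,& y_{2n+1}&=\textstyle\sum_{k>n}z^p_k .
\end{align*}
Both $b$ and $y$ solve $m_iy_i'=y_{i-1}-y_{i+1}$. Put $f_i=y_ib_{i+1}-y_{i+1}b_i$. Then $\sum f_i=\ell_1(z)=0$, and we set
\[
\xi_i=b_i^{-1}\sum_{j\ge i}f_j=-b_i^{-1}\sum_{j<i}f_j .
\]
The sequence $b_i$ is monotone near $\pm\infty$, and $b_{i\pm2}/b_i\to0$ as $i\to\pm\infty$. Using the first formula for $i\ge0$ and the second for $i<0$, we see that $(e^{\gamma_0i}\xi_i)\in\ell^2$. The derivative of the sum telescopes:
\[
m_i(b_i\xi_i)'=y_{i-1}b_{i+1}-y_{i+1}b_{i-1}=(b_{i+1}f_{i-1}+b_{i-1}f_i)/b_i .
\]
Substituting $f_i=b_i\xi_i-b_{i+1}\xi_{i+1}$ yields
\[
\xi_i'=k_i(\xi_{i-1}-\xi_{i+1}),\qquad k_i=\frac{b_{i-1}b_{i+1}}{m_ib_i^2}.
\]
The coefficient $k_i$ is a value of $\alpha$ for even $i$ and of $\beta$ for odd $i$.

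Let $\bar k_i$ be the corresponding bound from Lemma \ref{profile}. Put $\zeta_i=e^{\gamma_0i}\bar k_i^{-1/2}\xi_i$ and $d_i=e^{\gamma_0}\zeta_{i-1}-e^{-\gamma_0}\zeta_{i+1}$. Then $\zeta_i'=\varpi(k_i/\bar k_i)d_i$, where
\[
\varpi=\sqrt{0.374\cdot2.06}<0.878<0.881<\gamma_0 .
\]
Thus $(|\zeta_i|^2)'\le\frac\varpi4|2\zeta_i+d_i|^2$. The symbol of $\zeta\mapsto2\zeta+d$ has squared modulus $4(1+\cos k)^2+8\sin^2k\le16$. So $\|\zeta(1)\|\le e^{2\varpi}\|\zeta(0)\|$, while the shift $S$ contributes a factor $e^{-2\gamma_0}$. The map $z\mapsto\zeta$ therefore intertwines $\mathcal M$ with a strict contraction, and must vanish on $N$. Finally, $\xi=0$ means that $y$ is a multiple of $b$, that is, $z$ is a multiple of $U'$.
\end{proof}

\begin{corollary}\label{forced}
There are $C,\nu>0$ such that, for $\gamma\in\{1,3,5\}$ and any scalar function $\sigma$, solutions of $v'=\A v-\sigma U'+h$ satisfy
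\[
\|v(s)\|_{\gamma,s}\le Ce^{-4\nu(s-s_0)}\|v(s_0)\|_{\gamma,s_0}+C\sup_{s_0\le t\le s}e^{-4\nu(s-t)}\big(\|h\|_{\gamma,t}+|\ell_1(v)|+|\ell_2(v)|\big)(t).
\]
\end{corollary}

\begin{proof}
Work modulo $U'$, in time steps of length one. At each step subtract a vector of size $O(|\ell_1(v)|)$ to return to $\ker\ell_1$, and apply Proposition \ref{stab}. The component along $U'$ is then recovered from $\ell_2(v)$.
\end{proof}

\begin{lemma}[Fast waves]\label{family}
For large $c$ and $\delta=c^{-2}$, equation \eqref{fpu} has the solution $U_c(ct)$, where
\[
U_c(X)_n=\big(cR_\delta(n-X),\,c^2P_\delta(n-X-\tfrac12)\big).
\]
The profiles and their derivatives depend smoothly on $\delta\ge0$ in the norm $\sup e^{20|x|}|\cdot|$, and they equal $R,P$ at $\delta=0$. The energy of $U_c$ is $E(c)=c^4\mathcal E(\delta)$, with $\mathcal E$ smooth and positive.
\end{lemma}

\begin{proof}
Apply the implicit function theorem to $R_\delta=\chi*\chi*(\delta R_\delta+R_\delta^3)$ on even functions. By compactness we need only show that an even solution of $h=\chi*\chi*(ah)$ vanishes. Pairing with $R^3$ gives $\int R^3h=3\int R^3h$, so $\int R^3h=0$. Now $z_n=(h(n-s),(\chi*ah)(n-s-\frac12))$ solves \eqref{lin} and is fixed by $\mathcal M$. Averaging over $s\in[0,1]$ gives $\ell_1(z)=4\int R^3h=0$. By Proposition \ref{stab}, $h$ is a multiple of the odd function $dR/dx$. So $h=0$.
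\end{proof}

\subsection{The wave is not transparent}

A \emph{packet} is a solution of $W'=\A_0W$ of the form
\[
W_n(s)=\big(\sfr_n+(s-n)(\sfp_n-\sfp_{n+1}),\ \sfp_n\big),
\]
with $\sfr$ and $\sfp$ exponentially decaying. By Proposition \ref{stab}, $\Phi$ grows at most polynomially in the moving weighted norms. Hence
\begin{equation}\label{duh}
z(s)=W(s)+\int_{-\infty}^s\Phi(s,t)(\A-\A_0)W(t)\,dt
\end{equation}
solves \eqref{lin}, and $\ell_1(z)=0$. Let $Z=z-\ell_2(z)U'/\ell_2(U')$. Then $\ell_1(Z)=\ell_2(Z)=0$ and
\begin{equation}\label{proj}
Z'=\A Z-\sigma_0(Z)U',\qquad \sigma_0(Z)=\frac{\langle(\mathcal HU')',Z\rangle+\ell_2(\A Z)}{\ell_2(U')} .
\end{equation}
By Corollary \ref{forced}, $\|Z-W\|_{\gamma,s}$ and $|Z|_s$ decay exponentially as $|s|\to\infty$. By the same corollary, $Z$ is the only solution of \eqref{proj} and the two constraints with $\|Z-W\|_{\gamma,s}\to0$ as $s\to-\infty$.

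The term $f=Z'-\A_0Z$ decays exponentially in $|s|$, and faster than any exponential in $|n-s|$. So behind the wave $Z$ approaches the packet $W^{out}=W+\int_\R e^{(s-t)\A_0}f(t)\,dt$. Put
\[
\G(Z)=-\tfrac12\sum_na_n'\,(Z_n^r)^2 .
\]
Since $\ell_2(Z)=0$, we have $\frac12\langle\mathcal HZ,Z\rangle'=-\G(Z)$. Therefore
\begin{equation}\label{balance}
\int_\R\G(Z)\,ds=\tfrac12\|\sfp\|^2-\tfrac12\|\sfp^{out}\|^2 .
\end{equation}
If the incoming packet is static, meaning that $\sfp=0$, translation invariance gives $\sfp^{out}=\mathsf k*\sfr$ for an exponentially decaying sequence $\mathsf k$.

\begin{lemma}\label{opaque}
$\mathsf k\ne0$.
\end{lemma}

\begin{proof}
In \eqref{duh} take $\sfp=0$ and let $\sfr$ be the unit mass at $0$. Then $\|z-W\|_{1,s}\le C_K\min(1,e^{Ks})$ for every $K$. We have $\mathsf k_n=I_{n-1}-I_n$, where $I_n=\int a_nz_n^r\,ds$ tends to zero as $n\to-\infty$. Suppose that $\mathsf k=0$, so that every $I_n$ vanishes.

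For $L>1$ let $q(s)=\sum_jL^jz^r_{-j}(s-j)$. Then $|q-1|\le C_L(eL)^s$ and $\int aq=0$. Write $\partial^{-2}f(s)=\int_{-\infty}^s(s-t)f(t)\,dt$. By \eqref{lin},
\[
q=q_h:=1+Lh(\cdot-1)-2h+L^{-1}h(\cdot+1),\qquad h=\partial^{-2}(aq_h).
\]
For large $L$ the map $h\mapsto\partial^{-2}(aq_h)$ is a contraction in the norm $\sup(eL)^{-s}|h(s)|$, with constant $O(\log^{-2}L)$. On nonnegative $h$, the same is true if $q_h$ is truncated to lie between $\Omega/2$ and $2\Omega$, where $\Omega=1+Lh(\cdot-1)$. From now on $h$ is the fixed point of the truncated map.

We claim that $h\le\Omega/4$ for large $L$. This implies $\Omega/2\le q_h\le\Omega+1/(4L)$, so the truncation is inactive. Then $q=q_h>0$, which contradicts $\int aq=0$.

To prove the claim, note that $\Omega$ is increasing and convex, and tends to infinity pointwise as $L\to\infty$. For $\theta>0$ let
\[
\varrho(t)=\sup_T\ \limsup_{L\to\infty}\ \sup_{-T\le s\le t}\frac{\Omega(s-\theta)}{\Omega(s)}\in[0,1].
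\]
We have $\frac12\partial^{-2}(a\Omega)\le h\le2\partial^{-2}(a\Omega)$. Because $\Omega$ increases, the relative contribution of $(-\infty,-T')$ to these integrals tends to zero as $T'\to\infty$, uniformly in $L$ and locally uniformly in $s$. By log-concavity the ratio $a(t-\theta)/a(t)$ increases with $t$. Hence
\[
\varrho(t)\le\varrho(t+1)\le4\,\frac{a(t-\theta)}{a(t)}\,\varrho(t).
\]
The ratio tends to zero at $-\infty$. So $\varrho$ vanishes near $-\infty$, and therefore everywhere. As $\theta$ is arbitrary, convexity gives $\Omega/\Omega'\to0$ pointwise.

Once $\Omega'(0)\ge\Omega(0)$, convexity also gives $(s-t)\Omega(t)/\Omega(s)\le\min(\Omega(t)/\Omega'(t),1+|t|)$ for $s>t$. By dominated convergence, $\sup h/\Omega\to0$.
\end{proof}

\subsection{The wave absorbs a packet}

\begin{proposition}\label{absorb}
There are a packet $W$ with $\frac12\|\sfp\|^2=1$ and a number $\mathsf b>0$ such that, for every $\psi$, the solution $Z$ with incoming packet $W(\cdot+\psi)$ satisfies
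\[
\int_\R\G(Z)\,ds=1-\mathsf b\psi^2,\qquad\int_\R\sigma_0(Z)\,ds=0 .
\]
\end{proposition}

\begin{proof}
The reflection $(z^r_n,z^p_n)(s)\mapsto(z^r_{-n},z^p_{1-n})(-s)$ fixes $U$ and preserves \eqref{proj} and the constraints. It exchanges incoming and outgoing packets. So Lemma \ref{opaque} yields a packet with $\sfp\ne0$ and $\sfp^{out}=0$. Subtract from it its translate $W_{n-1}(s-1)$, and normalize. The second identity then follows from translation invariance.

The difference $W(\cdot+\psi)-W$ is the static packet with strain $\psi(I-S)\sfp$. So \eqref{balance} gives the first identity, with $\mathsf b=\frac12\|\mathsf k*(I-S)\sfp\|^2$. This is positive, because the Fourier transforms of both factors are analytic and not identically zero.
\end{proof}

\section{Nonlinear Growth}

We now place a long sequence of these packets in the path of a fast wave. In Sections 3.1 and 3.2 we construct a solution which delivers each packet at a prescribed time. In Sections 3.3 and 3.4 we derive equations for the energy of the wave and for its delay. In Section 3.5 we choose its initial speed so that it arrives on time forever.

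Fix $\epsilon\in(0,1)$ and let
\[
G(t)=1+\sup\{\|r(s)\|_\infty:\ |s|\le t,\ u(0)\in B_\epsilon\}.
\]
Until Section 3.6 we assume that
\begin{equation}\label{slow}
G(t)=o(t^{1/3})\qquad\text{as }t\to\infty .
\end{equation}

We choose a small $\eta>0$, then a large integer $D$, and finally a large $E_0=E(c_0)$. Put $\epsilon_1=\epsilon/10$ and $\kappa=\epsilon_1^2/(512D)$. Constants without subscripts do not depend on these parameters. The symbol $o(1)$ refers to $E_0\to\infty$ and is uniform in space and time.

Let $\psi_*=\sqrt{\eta/\mathsf b}<\frac18$. Put $W^\varphi=W(\cdot+\psi_*+\varphi)$, and let $Z^\varphi$ be the corresponding solution of \eqref{proj}. It is affine in $\varphi$, and
\[
g(\varphi):=\int_\R\G(Z^\varphi)\,ds=1-\mathsf b(\psi_*+\varphi)^2,\qquad g(0)=1-\eta .
\]
We decrease $\nu$ so that $\nu\le\frac18$ and all exponentially decaying quantities attached to these packets decay at a rate of at least $4\nu$.

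\subsection{Schedules and Backgrounds}

A \emph{schedule} is a Lipschitz function $\bE(X)$ with $\bE=E_0$ for $X\le E_0$, with $0\le\bE'\le1$, and with $\bE(X)\ge\kappa X$. It determines a speed and an arrival time by
\[
E(\bc(X))=\bE(X),\qquad\tau(X)=\int_0^X\frac{dY}{\bc(Y)} .
\]
For $X\ge-1$ and $N=E_0+|X|$, assumption \eqref{slow} gives
\begin{equation}\label{slow2}
\bc(X)\ge N^{1/4}/C_\kappa,\qquad|\tau(\pm10N)|\le C_\kappa N^{3/4},\qquad G(C_\kappa N^{3/4})=o(N^{1/4}).
\end{equation}

An \emph{amplitude sequence} is a sequence $x_j\in[-1,1]$ supported on multiples $j\ge2E_0$ of $D$. We write $(x\star Y)_n(s)=\sum_jx_jY_{n-j}(s-j)$ and
\[
\Sigma(X)=\frac\nu2\sum_jx_j^2e^{-\nu|X-j|},\qquad\omega=\Sigma^{1/2}+\bE^{-5}.
\]
Thus $\omega\le C$, $|\omega'|\le\nu\omega$ and $\sum|x_j|e^{-\nu|X-j|}\le C\omega(X)$.

A \emph{background} for $x$ and $\bE$ is a solution $w$ of \eqref{fpu}, with data in $B_\epsilon$ that vanish for $n<2E_0$, such that
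\begin{equation}\label{bg}
\big|(\bc(n)w^r_n,w^p_n)(\tau(n))-(x\star W^0)_n(n)\big|\le\bE(n)^{-10}\qquad(n\ge-E_0).
\end{equation}

\begin{lemma}\label{near}
Let $w$ be a background. Let $X\ge-1$, $|\varphi|\le1$ and $t=\tau(X)+\varphi/\bc(X)$. Then
\begin{gather}
\big|(\bc(X)w^r,w^p)(t)-(x\star W^\varphi)(X)\big|_X\le C\bE(X)^{-1/2}\omega(X),\label{near1}\\
\sum_{n\le X}e_n(w(t))\le(1+\eta)\sum_{j\le X}x_j^2+C .\label{near2}
\end{gather}
\end{lemma}

\begin{proof}
Freeze $\bc$, $\bE$ and $\omega$ at $X$. Put $\tilde w(s)=(\bc w^r,w^p)(\tau(X)+(s-X)/\bc)$ and $L=\bE^{1/4}$. We work in the window $|n-X|\le L$, $|s-X|\le2L$. There \eqref{bg} prescribes $\tilde w_n$ at a time $s_n=n+O(\bE^{-1/2})$. By \eqref{slow2},
\[
\tilde w'=\A_0\tilde w+J(\mathsf a\tilde w^r,0),\qquad \mathsf a_n=\bc^{-2}(1+(w_n^r)^2)=o(1).
\]

Let $\mathsf N$ be the supremum of $e^{-(|n-X|+|s-n|)/8}|\tilde w_n(s)|$ over the window. Integrating from $s_n$, first for $\tilde w^p_n$ and then for $\tilde w^r_n$, gives $\mathsf N\le C\omega+o(1)\mathsf N$. Sites at the edge of the window contribute only $O(e^{-L/9})$, since $\tilde w$ is polynomially bounded in $L$ by \eqref{upper}. So $\mathsf N\le C\omega$, and consequently
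\[
|\mathsf a_n\tilde w_n^r|\le C\bc^{-2}\omega\,e^{3(|n-X|+|s-n|)/8}.
\]
Integrating again, up to $s=X+\varphi$, proves \eqref{near1} for $|n-X|\le L-1$. At the other sites \eqref{near1} follows from \eqref{upper}.

Next let $\mathcal S_k=\sum_{n\le k}e_n(w(\tau(k)))$, so that $\mathcal S_0=0$. By \eqref{near1},
\[
\mathcal S_k-\mathcal S_{k-1}=e_k(w(\tau(k)))-\int_{\tau(k-1)}^{\tau(k)}j_{k-1}\,dt=\tfrac12(x*\sfp)_k^2+o(1)\,\omega(k)^2 .
\]
Now sum over $k$. The cross terms between different packets have relative size $O(e^{-\nu D})$. Passing from $\mathcal S_{\lfloor X\rfloor}$ to the left side of \eqref{near2} costs $O(1)$.
\end{proof}

\subsection{Existence of a Background}\label{secBU}

Condition \eqref{bg} prescribes $w$ on a curve far in the future, and we need $w$ to be bounded at time zero. The following lemma reduces this to conservation of energy.

\begin{lemma}\label{BU}
Let $\Psi:[-1,1]^d\to\R^{d-k}$ be continuous and odd, with $k\ge2$. Then $\Psi$ has a zero at which at least $k$ coordinates exceed $\frac12$ in modulus.
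\end{lemma}

\begin{proof}
Choose $v_1,\dots,v_d\in\R^{k-1}$ such that any $k-1$ of them are independent. Let $\phi$ be odd and continuous, with zero set $[-\frac12,\frac12]$. The Borsuk--Ulam theorem states that an odd continuous map from $S^{d-1}$ to $\R^{d-1}$ has a zero. So $y\mapsto(\Psi(y),\sum\phi(y_l)v_l)$ vanishes at a point on the boundary of the cube. At that point some $\phi(y_l)$ is nonzero. By independence, at least $k$ of them are.
\end{proof}

\begin{proposition}\label{exist}
There is an amplitude sequence $x$ such that
\begin{equation}\label{match}
\bE(X)=E_0+(1-\eta)\sum_jx_j^2\min(1,(X-j)_+)
\end{equation}
is a schedule, and there is a background $w$ for $x$ and $\bE$.
\end{proposition}

\begin{proof}
For $N=4^i\lceil E_0\rceil$, $i=0,1,\dots$, we construct in turn amplitudes $x^N$ and data $w^N(0)\in B_\epsilon$, both supported in $[2N,3N]$, such that
\begin{equation}\label{dense}
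|x^N_j|\le\epsilon_1,\qquad\sum_j(x^N_j)^2\ge\frac{\epsilon_1^2N}{16D}.
\end{equation}
Suppose that the earlier blocks have been fixed. They ensure that $\bE(N)\ge4\kappa N$. For each trial $x^N$, define $\bE$ by \eqref{match} up to $X=4N$, and continue it with slope one. This is a schedule, and it is a continuous and \emph{even} function of $x^N$.

We regard $w^N(0)$ and $x^N$ as unknowns, bounded by $\epsilon$ and $\epsilon_1$ respectively. We impose the equations
\begin{equation}\label{odd}
(\bc(n)w^{N,r}_n,w^{N,p}_n)(\tau(n))=(x^N\star W^0)_n(n)\qquad\text{for }\operatorname{dist}(n,[2N,3N])\le\frac N{16D}.
\end{equation}
Since $V$ is even, these equations are odd in the unknowns. There are at least $2(N+1)+N/D-1$ unknowns and at most $2(N+1)+N/(4D)$ equations. By Lemma \ref{BU} there is a solution in which at least $N/(2D)$ unknowns exceed half of their bound.

At the remaining sites both sides of \eqref{odd} are $O(e^{-(N+|n|)/C_D})$, by \eqref{cone} and \eqref{slow2}. So $w^N$ is a background for $x^N$. By the same estimates, its energy to the right of $4N$ at time $\tau(4N)$ is negligible. Hence \eqref{near2} gives $H(w^N)\le3\epsilon_1^2N/D$. At most $8H(w^N)/\epsilon^2\le N/(4D)$ coordinates of $w^N(0)$ can therefore exceed $\epsilon/2$. So at least $N/(4D)$ amplitudes exceed $\epsilon_1/2$, which proves \eqref{dense}.

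Now let $x=\sum x^N$, and let $w$ be the solution with data $\sum w^N(0)\in B_\epsilon$. If $N\le n\le4N$, all the other blocks lie at a distance of at least $N/4$ from $n$. By \eqref{cone} and \eqref{slow2} they change the terms in \eqref{bg} by an amount that is exponentially small in $N$. For $|n|\le\lceil E_0\rceil$ both terms are exponentially small in $E_0$.
\end{proof}

\subsection{$(z,c,X)$ Coordinates}

Fix $x$, $\bE$ and $w$ as in Proposition \ref{exist}. For $\Delta_0\in[-1,1]$ let $u$ be the solution of \eqref{fpu} with
\[
u(0)=U_{c^0}(0)+w(0),\qquad E(c^0)=E_0+\Delta_0 .
\]
Note that $\|U_{c^0}(0)-U_{c_0}(0)\|_\infty=o(1)$. We write $u=U_c(X)+\tilde z$, with
\begin{equation}\label{orth}
\langle H'(U_c),\tilde z\rangle=\langle H''(U_c)\partial_XU_c,\tilde z\rangle=0,
\end{equation}
and set
\[
z=(c\tilde z^r,\tilde z^p),\qquad\hat w=(cw^r,w^p),\qquad v=z-\hat w,\qquad\delta=c^{-2}.
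\]
Since $dE/dc>0$ and $\ell_2(U')>0$, the implicit function theorem continues this decomposition as long as $\delta|z|_X$ is small. Initially $X$, $c-c^0$ and the weighted norms of $v$ are exponentially small in $E_0$. The conditions \eqref{orth} imply that $\ell_i(z)=O(\delta|z|_X)$.

We take $X$ as the independent variable, and omit it from the notation for norms. Put $\lambda=c\,dt/dX$ and $\sigma=c^2(1-\lambda)$. Let $U^\delta(X)$ be defined like $U(X)$, with $R_\delta,P_\delta$ in place of $R,P$. Then
\begin{align}
z'&=\lambda J\big((\delta+3R_\delta^2)z^r+3\delta R_\delta(z^r)^2+\delta^2(z^r)^3,\ z^p\big)-\sigma\partial_XU^\delta+\frac{c'}c\big((z^r,0)-c^2\Gamma\big),\label{zeq}\\
\hat w'&=\lambda J\big(\delta\hat w^r+\delta^2(\hat w^r)^3,\ \hat w^p\big)+\frac{c'}c(\hat w^r,0),\label{weq}
\end{align}
where $\Gamma=(\partial_cU_c^r,c^{-1}\partial_cU_c^p)=O(e^{-20|n-X|})$.

Differentiate the first condition in \eqref{orth} and use the second. This gives
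\[
\dot c\,\Big(\frac{dE}{dc}-\langle H''(U_c)\partial_cU_c,\tilde z\rangle\Big)=-c\,\big\langle\partial_XU^r_c,\ 3U^r_c(\tilde z^r)^2+(\tilde z^r)^3\big\rangle .
\]
Together with the derivative of the second condition, this yields
\begin{equation}\label{mod}
\frac{d}{dX}E(c)=\G(z)+O\big(\delta(1+|z|)|z|^2\big),\qquad\sigma=\sigma_0(z)+O\big(\delta(1+|z|)|z|\big).
\end{equation}
In particular $cc'=O(\delta|z|^2)$ and $\lambda=1+O(\delta|z|)$. Subtracting \eqref{weq} from \eqref{zeq}, we obtain
\begin{equation}\label{veq}
v'=\A v+(\A-\A_0)\hat w-\sigma U'+h_1+h_2,
\end{equation}
where, for $\gamma\in\{1,3,5\}$,
\[
h_1=\lambda\delta^2J\big(((z^r)^2+z^r\hat w^r+(\hat w^r)^2)v^r,\ 0\big),\qquad
\|h_2\|_\gamma\le C\delta(1+|z|)(\|v\|_\gamma+|z|).
\]

The \emph{energy excess} and the \emph{delay} of the wave are
\[
\Delta=E(c)-\bE,\qquad\varphi=\bc\,(t-\tau).
\]
We have $\varphi'=\lambda\bc/c-1+\varphi\bc'/\bc$ and $\bE'\le C\Sigma$. So if $|\Delta|\le\bE^{3/4}$ and $|\varphi|\le1$, then
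\begin{equation}\label{phase}
\varphi'=-\mu\,\frac\Delta\bE-\frac{\bc}{c^3}\,\sigma+O(\Sigma/\bE),\qquad\mu=\tfrac14+o(1).
\end{equation}

\begin{proposition}[The wave persists]\label{persist}
As long as $|\varphi|\le\psi_*$, the decomposition persists and
\[
\|v\|_1+\|v\|_5\le C\omega,\qquad|\Delta|<\bE^{3/4}.
\]
\end{proposition}

\begin{proof}
We assume the bounds
\[
\|v\|_1+\|v\|_5\le\bE^{1/10},\qquad\|\tilde z^r\|_\infty\le\eta^{1/5}c,\qquad|\Delta|\le\bE^{3/4},
\]
which hold initially, and improve each of them.

By Lemma \ref{near}, $|\hat w|\le C\omega$, and hence $|z|\le C\omega+\|v\|_1$. By \eqref{slow2}, $\delta\|\hat w^r\|_\infty=o(1)$. So $\|h_1\|_\gamma\le C\eta^{2/5}\|v\|_\gamma$. Also $|\ell_i(v)|\le C\omega+C\delta\|v\|_1$. Apply Corollary \ref{forced} to \eqref{veq} with $\gamma=1$ and $\gamma=5$, and recall that $|\omega'|\le\nu\omega$. For small $\eta$ the terms containing $v$ can be absorbed, and $\|v\|_1+\|v\|_5\le C\omega$.

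For the second bound we estimate the energy left behind the wave. The quantity $\sum_n(e_n(u)-e_n(w))$ is conserved and equals $E_0+O(1)$. Choose $L=L(\eta)$ so that the part of $U_c(X)$ in $n\le X-L$ has energy at most $\eta E(c)$. The bounds on $v$ and $\hat w$ show that
\[
\sum_{n>X-L}(e_n(u)-e_n(w))\ge(1-\eta)E(c)-C_Lc^2 .
\]
With \eqref{near2} and \eqref{match}, this gives
\[
\sum_{n\le X-L}e_n(u)\le E_0+(1+\eta)\sum_{j\le X}x_j^2-(1-\eta-o(1))\bE\le C\eta\bE .
\]
Hence $|\tilde z_n^r|\le C\eta^{1/4}c$ for $n\le X-L$. For $n>X-L$ we have $|\tilde z^r_n|\le|w_n^r|+C_L/c=o(c)$.

Finally, $|\Delta'|\le C$ by \eqref{mod}. Suppose that $|\Delta|$ reached $\bE^{3/4}$ at some $X$. By \eqref{phase}, $\varphi'$ would have one sign, and modulus at least $\frac1{10}\bE(X)^{-1/4}$, on $[X-\bE(X)^{1/2},X]$. This contradicts $|\varphi|\le\psi_*$.
\end{proof}

\subsection{Modulation Equations}

\begin{proposition}\label{reduced}
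As long as $|\varphi|\le\psi_*$, there are functions $\tilde\Delta=\Delta+O(\Sigma)$ and $\tilde\varphi=\varphi+O(\bE^{-1/2})$ such that
\begin{align}
\tilde\Delta'&=\big(g(\varphi)-g(0)+O(e^{-\nu D})+o(1)\big)\Sigma+O(\bE^{-10}),\label{red1}\\
\tilde\varphi'&=-\mu\tilde\Delta/\bE+O(\bE^{-3/4}\omega).\label{red2}
\end{align}
\end{proposition}

\begin{proof}
We now know that $|z_n|+|\hat w_n|\le Ce^{|n-X|}$. Hence $\|h_1\|_3\le C\delta^2(\|v\|_1+\|v\|_5)$, and $\|h_1+h_2\|_3\le C\delta\omega$. Also $|\varphi'|+|c/\bc-1|\le C\bE^{-1/4}$.

Consider the difference $v-x\star(Z^\varphi-W^\varphi)$, where $\varphi=\varphi(X)$. By \eqref{proj}, \eqref{veq} and \eqref{near1}, it solves the equation of Corollary \ref{forced}, with $\|h\|_3$ and both $\ell_i$ of size $O(\bE^{-1/4}\omega)$. It is exponentially small initially. So it is $O(\bE^{-1/4}\omega)$ in the norm $\|\cdot\|_3$. The coefficients of $\G$ and $\sigma_0$ decay faster than any exponential, and so \eqref{mod} becomes
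\[
\frac d{dX}E(c)=\G(x\star Z^\varphi)+O(\bE^{-1/4}\omega^2),\qquad\sigma=\sigma_0(x\star Z^\varphi)+O(\bE^{-1/4}\omega).
\]

The terms of $\G(x\star Z^\varphi)$ that involve two different packets total $O(e^{-\nu D}\Sigma)$. Each of the functions
\[
\G(Z^\varphi)(s)-g(0)1_{[0,1]}(s)-(g(\varphi)-g(0))\tfrac\nu2e^{-\nu|s|}\qquad\text{and}\qquad\sigma_0(Z^\varphi)(s)
\]
has integral zero, by Proposition \ref{absorb}. So they have primitives $\Theta_1^\varphi(s)$ and $\Theta_2^\varphi(s)$ which, with their derivatives in $\varphi$, are $O(e^{-\nu|s|})$. Set
\[
\tilde\Delta=\Delta-\sum_jx_j^2\,\Theta_1^\varphi(X-j),\qquad\tilde\varphi=\varphi+\bc^{-2}\sum_jx_j\Theta_2^\varphi(X-j).
\]
Then \eqref{red1} follows from \eqref{match}, and \eqref{red2} follows from \eqref{phase}.
\end{proof}

\subsection{Phase Locking}

A late wave absorbs less energy than planned, and so becomes later still. This instability allows a shooting argument.

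\begin{lemma}\label{noreturn}
Suppose that $|\varphi|\le\psi_*$ up to $X_2$. If $|\varphi|\ge\psi_*/4$ on $[X_1,X_2]$, with equality at both ends, then $|\varphi|\le\psi_*/4+o(1)$ on $[X_1,X_2]$.
\end{lemma}

\begin{proof}
We treat $\varphi>0$; the other case follows by reversing signs. Here $g(\varphi)-g(0)\le-\eta/4$. We may remove the last term of \eqref{red1} by adding its integral over $[X,X_2]$ to $\tilde\Delta$, and this does not affect \eqref{red2}. For large $D$ we then have $\tilde\Delta'\le-\eta\Sigma/8$.

Let $X_*\in[X_1,X_2]$, and suppose first that $\tilde\Delta(X_*)\le0$. Put $\mathcal I(X)=\int_{X_*}^X\Sigma$. For $X\ge X_*$ and any $N>0$,
\[
\tilde\varphi'\ \ge\ \frac{\eta\,\mathcal I}{40\bE}-C\bE^{-3/4}\sqrt{\mathcal I'}-C\bE^{-5}
\ \ge\ -\frac1{N\bE}-\frac{C_\eta}{\bE^{1/2}}\,\frac{\mathcal I'}{\mathcal I+1/N}-C\bE^{-5}.
\]
Use this with $N=2^kE_0$ on the range $N/2\le E_0+X\le N$, where $\bE\ge N/C_\kappa$ and $\mathcal I\le CN$. The integral of the right side over this range is at least $-C_{\eta,\kappa}N^{-1/2}\log N$. Summing over $k\ge0$ gives $\varphi(X_2)\ge\varphi(X_*)-o(1)$.

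If $\tilde\Delta(X_*)>0$, the same argument on $[X_1,X_*]$, with $\mathcal I=\int_X^{X_*}\Sigma$, gives $\varphi(X_1)\ge\varphi(X_*)-o(1)$.
\end{proof}

\begin{proposition}\label{lock}
For some $\Delta_0\in[-1,1]$ we have $|\varphi|\le\frac34\psi_*$ for all positive times. Consequently \eqref{slow} implies alternative (b) of Theorem \ref{accel}.
\end{proposition}

\begin{proof}
Let $O_\pm$ be the set of $\Delta_0$ for which $\pm\varphi$ exceeds $\frac34\psi_*$ before $|\varphi|$ first reaches $\psi_*$. These sets are open, by continuous dependence. Since $\varphi=o(1)$ initially, Lemma \ref{noreturn} shows that they are disjoint.

For $X\le E_0$ the function $\Sigma$ is exponentially small, and Proposition \ref{reduced} gives $\varphi=-\Delta_0X/(4E_0)+o(1)$. So $\mp1\in O_\pm$. By connectedness, some $\Delta_0$ lies in neither set.

For this value, Proposition \ref{persist} applies for all time. Thus $c^4\asymp\bE(X)\asymp X$ and $t=\tau(X)+O(1)\asymp X^{3/4}$ as $X\to\infty$, while $|z|_X\le C$.
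\end{proof}

\subsection{Proofs of the Main Results}

We no longer assume \eqref{slow}. For $M>0$ define
\[
\theta_M=\limsup_{t\to\infty}\ t^{-4/3}\sup_{u(0)\in B_M}\ \sup_ne_n(t).
\]
This is nondecreasing in $M$, and it is finite by \eqref{upper}.

\begin{lemma}\label{baire}
Let $u_*$ be a sequence that tends to zero at $\pm\infty$. The data in $u_*+B_M$ for which $\limsup t^{-4/3}\sup_ne_n(t)\ge\theta_M$ form a dense $G_\delta$ set.
\end{lemma}

\begin{proof}
This set is $\bigcap_kO_k$, where $O_k$ consists of the data for which $e_n(t)>(\theta_M-1/k)t^{4/3}$ for some $n$ and some $t>k$. By \eqref{upper} and \eqref{cone}, each $e_n(t)$ is continuous on bounded sets in the product topology. So $O_k$ is open.

By the definition of $\theta_M$, some $y\in B_M$ satisfies this strict inequality. Given a point of $u_*+B_M$ and a finite set of sites, keep its values on that set, and replace it elsewhere by $u_*+S^{-l}y$. For large $l$ the result lies in $O_k$, by continuity and translation invariance. So $O_k$ is dense, and Baire's theorem applies.
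\end{proof}

\begin{proof}[Proof of Theorem \ref{accel}]
We may assume that $\epsilon<1$. Suppose that \eqref{slow} holds. Then Proposition \ref{lock} gives (b). The solution in (b) has maximal growth, because its strain near $X(t)$ is of order $c(t)$.

Suppose instead that \eqref{slow} fails. Then $\theta_\epsilon>0$, by time reversibility and because $e_n\ge r_n^4/4$. Lemma \ref{baire} with $u_*=0$ gives (a), and with $u_*=U_c(0)$ it gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{accel}, some bounded datum has maximal growth. So $\theta_M>0$ for all large $M$. Now apply Lemma \ref{baire} with $u_*=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{light}]
For arbitrarily large $t$ there is, after a translation, a datum in $B_M$ with $e_0(t)\ge\frac12\theta_Mt^{4/3}$. Replace it by zero for $|n|>\lambda t^{4/3}$. The new solution has total energy at most $C_M(1+\lambda t^{4/3})$. For small $\lambda$ and large $t$ this is less than $\frac14\theta_Mt^{4/3}$.
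\end{proof}

\section{Appendix: Form of the limiting solitary wave}

Here we prove Lemma \ref{profile}. We use the normalized iteration of English and Pego \cite{EP} and its monotonicity, as in Herrmann \cite{H}. Let $\mathcal C$ be the set of even, log-concave probability densities with variance at most $4/27$. For $f\in\mathcal C$ put
\[
\pi=\chi*f,\qquad\rho=\chi*\pi,\qquad\mathcal Tf=\rho^3\Big/\int\rho^3 .
\]
These functions are even and log-concave, and $|\rho'|\le1$.

\medskip\noindent\emph{Step 1: Bounds on $\rho$.}
Let $Y$ have density $f$. Its law is a mixture of uniform laws on intervals $[-l,l]$, with $\mathbb El^2\le4/9$. For each of these uniform laws $\mathbb E|Y+t|\le\sqrt{t^2+l^2/4}$. By Jensen's inequality, $\mathbb E|Y+t|\le\sqrt{t^2+1/9}$. Since $\rho(x)=\mathbb E(1-|x-Y|)_+$, we get
\begin{equation}\label{A1}
1-\sqrt{x^2+\tfrac19}\ \le\ \rho(x)\ \le\ \mathbb E(1-x+Y)_+\ \le\ \tfrac12\Big(1-x+\sqrt{(1-x)^2+\tfrac19}\Big).
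\end{equation}
In particular $\rho(0)\ge\frac23$ and $\rho(1)\le\frac16$.

The function $m(x)=\mathbb E(Y-x)_+$ decreases, and $\rho(x)=1-x-2m(x)+m(1-x)+m(1+x)$. So for $0\le t\le\frac12$,
\begin{equation}\label{A2}
\rho(t)\le1-t,\qquad\rho(t)+\rho(1-t)\le1,\qquad\rho(t)+2\rho(1-t)\le1+t .
\end{equation}

\noindent\emph{Step 2: $\mathcal T$ preserves $\mathcal C$.}
Let $w(y)$ be half the length of $\{\rho>y\}$, and put $q(w)=w^3-\frac49w$. We must show that
\[
\int_0^\infty(x^2-\tfrac4{27})\rho^3\,dx=\int_0^1y^2q(w(y))\,dy\le0 .
\]
By \eqref{A1}, $\sqrt{(1-y)^2-1/9}\le w\le\bar w:=1-y+1/(36y)$ for $y\le\frac23$. By \eqref{A2}, $w\le1-y$ for $y\ge\frac12$.

Since $\int w^3\,dy=\frac32\int_\R x^2\rho\le\frac{17}{36}$, the range $y\le0.01$ contributes less than $0.00005$. For $y\le\frac12$ we have $w\ge\sqrt5/6$ and $\bar w\ge5/9$. As $q$ is convex and $q(\sqrt5/6)<q(5/9)$, it follows that $q(w)\le q(\bar w)$. Direct integration gives
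\[
\int_{0.01}^{1/2}y^2q(\bar w)\,dy\le0.016665-0.013116<0.00355 .
\]
For $y\ge\frac12$ we have $q(w)\le0$. On $[0.5,0.6]$, $[0.6,0.63]$ and $[0.63,0.65]$ we have $w\ge0.221$, $0.16$ and $0.1067$ respectively. There $-q(w)\ge0.087$, $0.067$ and $0.046$. So these three intervals contribute less than $-0.0037$, and the total is negative.

\medskip\noindent\emph{Step 3: A fixed point.}
Let $\mathcal J(f)=\|\chi*f\|_2/\|f\|_{4/3}$. By the Cauchy--Schwarz and H\"older inequalities,
\[
\|\chi*\mathcal Tf\|_2\|\chi*f\|_2\ge\langle\mathcal Tf,\rho\rangle=\|\mathcal Tf\|_{4/3}\|\rho\|_4\ge\|\mathcal Tf\|_{4/3}\,\frac{\|\chi*f\|_2^2}{\|f\|_{4/3}} .
\]
So $\mathcal J(\mathcal Tf)\ge\mathcal J(f)$, with equality only if $\mathcal Tf=f$. The set $\mathcal T\mathcal C$ is uniformly Lipschitz and tight, and hence precompact in $L^1\cap L^\infty$. Any limit point $f$ of an orbit of $\mathcal T$ is therefore a fixed point in $\mathcal C$.

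Set $I^{-2}=\int\rho^3$, $R=I\rho$ and $P=I\pi$. Then $R=\chi*P$ and $P=\chi*R^3$. Both functions are positive, since convolution with $\chi$ would enlarge a bounded support. From now on $x\ge0$, and a subscript $\pm$ denotes evaluation at $x\pm\frac12$.

\medskip\noindent\emph{Step 4: The bound on $\alpha$.}
We have $\alpha=\rho_-^3\rho_+^3/(\chi*\rho^3)^2$. For $x\ge\frac12$, log-concavity gives $l:=\frac32\log(\rho_-/\rho_+)\ge\frac32\log(\rho(0)/\rho(1))\ge\log8$. It also gives $\alpha\le(l/\sinh l)^2<0.28$.

For $x\le\frac12$ put $t=\frac12-x$ and $\varsigma=\chi*\rho$. Jensen's inequality gives $\alpha\le(\rho_-\rho_+/\varsigma^2)^3$, and \eqref{A2} gives $\rho_-\rho_+\le\min(\frac14,\frac18(1+t)^2)$. Since $0.72^3<0.374$, it suffices to show that
\[
\varsigma(x)\ge\min\big(0.59,\ (1+t)/2.4\big).
\]
For $x\le0.3$ this follows from $(\chi*\chi*\chi)(y)\ge\frac34-y^2$, which yields $\varsigma(x)\ge\frac34-\frac4{27}-x^2$. For $t\le0.2$ it follows from \eqref{A1}, which yields $\int_1^\infty\rho\le\frac1{27}$ and
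\[
\varsigma(x)=\int_0^1\rho+\int_0^t(\rho(y)-\rho(1-y))\,dy\ge\tfrac12-\tfrac1{27}+0.31\,t .
\]

\noindent\emph{Step 5: The bound on $\beta$.}
Put $\rho_0=\rho(0)$ and $y=(\rho/\rho_0)^2$. Since $|\rho'|\le1$,
\[
\rho_0^2-I^{-2}=\int\rho(\rho_0^2-\rho^2)\,dx\ge\tfrac12\rho_0^4 .
\]
Hence $\beta_0:=\frac34I^{-2}\rho_0^{-4}\le\frac34(\rho_0^{-2}-\frac12)\le\frac{21}{16}$. From $\pi_-+\pi_+\le1$ we get $\beta\le\beta_0/y^2$.

By log-concavity, $Q(x):=P_+/R^3=\int_0^1R(x+s)^3R(x)^{-3}\,ds$ decreases, and $Q\le R/(3|R'|)$. Also $Q(0)\le I/(2R(0)^3)$ and $P_-=P_++|R'|$. Therefore
\[
\beta=3R^2Q^2+3Q|R'|/R\le\beta_0y+1 .
\]
Using the first bound for $y\ge0.8$ and the second for $y\le0.8$ gives $\beta\le2.06$. \qed

\end{document}
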